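\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ff}{\boldsymbol f}
\newcommand{\bs}{\boldsymbol s}
\newcommand{\PP}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\CH}{CH}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
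\theoremstyle{definition}
\newtheorem{subsec}[theorem]{}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\begin{document}

\title{Geometric Gorenstein linkage of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14M06, 13C40}
\keywords{Gorenstein ring, fiber product, geometric link, biliaison, Bourbaki ideal, Rao module.}

\begin{abstract}
Two equidimensional subschemes of $\PP^n$ without common components are \emph{geometrically linked} if their union is arithmetically Gorenstein. It is proved that reduced subschemes of pure codimension $c\ge3$ are connected by an even number of geometric links if and only if the $c$th syzygies of their coordinate rings are stably isomorphic up to twist. All intermediate schemes can be chosen reduced and, in positive dimension, irreducible. It follows that geometric and algebraic Gorenstein links generate the same equivalence relation on generic complete intersections. The proof rests on a classification, valid on every smooth arithmetically Gorenstein variety, of the relation generated by linear equivalence on normal arithmetically Cohen-Macaulay subvarieties.
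\end{abstract}

\maketitle

\section*{Introduction}

We classify reduced subschemes of projective space up to geometric Gorenstein linkage.

Let $A$ be a polynomial ring over an algebraically closed field. Unmixed homogeneous ideals $I$ and $J$ of height $c$ are (algebraically) \emph{linked} if $K:I=J$ and $K:J=I$ for some homogeneous ideal $K$ of height $c$ with $A/K$ Gorenstein. The link is \emph{geometric} if $I$ and $J$ have no common associated prime. In that case
\[
A/K\cong A/I\times_{A/(I+J)}A/J\,.
\]
Ananthnarayan, Avramov, and Moore \cite{AAM} found strong restrictions on Gorenstein fiber products, and pointed to linkage as an approach to classifying the Cohen-Macaulay quotients of a Gorenstein ring. We show that, for reduced quotients of $A$, there are enough Gorenstein fiber products to carry out the whole classification.

The model is codimension $2$. There, by work of Gaeta, Peskine and Szpiro \cite{PS}, and Rao \cite{R1,R2}, completed by Nollet and Nagel \cite{N1}, even linkage classes are determined by stable classes of syzygies. For higher codimension, Kleppe, Migliore, Mir\'o-Roig, Nagel, and Peterson \cite{K} asked whether every Cohen-Macaulay ideal is in the linkage class of a complete intersection. Hartshorne \cite[1.2--1.4]{Ha} asked whether Rao's theorem holds for curves in $\PP^n$, and whether links by twisted anticanonical divisors suffice. Positive answers to the first question were obtained for Gorenstein ideals \cite{CDH}, for generically Gorenstein ideals after adjoining a variable \cite{MN2}, and for up to $33$ general points in $\PP^3$ in characteristic zero \cite{EHS}. Somasundaram \cite{So} recently settled it for quotients of dimension at most $2$.

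These questions allow algebraic links, which may pass through highly non-reduced schemes. For links by complete intersections this makes no difference: Rao \cite{R2} showed that a chain between generic complete intersections can be made geometric. One uses there that a linking ideal can be replaced by a general one. Gorenstein ideals offer no such freedom, and Migliore and Nagel \cite{MN1} ask whether geometric Gorenstein links generate the same relation as algebraic ones.

Our main result, Theorem \ref{main}, concerns reduced schemes $X$ and $X'$ of pure codimension $c\ge3$ in $\PP^n$. It states that if the $c$th syzygies of their coordinate rings are stably isomorphic up to twist, then there is a chain
\[
X=X_0,\ X_1,\ \dots,\ X_{2m}=X'
\]
of \emph{geometric} links, whose intermediate members are \emph{integral} when $\dim X\ge1$ and are finite sets of distinct points when $\dim X=0$. The hypothesis is known to be necessary, even for algebraic links. Thus the question of Migliore and Nagel has a positive answer for generic complete intersections; see Corollary \ref{generic}. We do not treat schemes that are only generically Gorenstein, and we do not claim that the $X_i$ are smooth in positive dimension.

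Theorem \ref{main} is deduced from Theorem \ref{classification}, in which $\PP^n$ is replaced by any arithmetically Gorenstein variety that is smooth in codimension $c$. In that generality a second invariant appears, with values in a Grothendieck group, and the two invariants together classify subschemes up to biliaison on normal subvarieties.

For the proof we attach a class of varieties to a \emph{module} of codimension $c$. To do so we place the module on a complete intersection of codimension $c-2$ and take Bourbaki ideals, following Rao. Reductions to codimension $2$ are also used in \cite{CDH} and \cite{So}, and Nagel \cite{N2} showed how flexible linkage becomes once modules are admitted. The new step is Theorem \ref{key}: a change of one equation of the complete intersection is realized by a linear equivalence on a normal variety. In Section \ref{sec:exact} we deduce that the class of a module does not change when certain exact sequences are split, which reduces the problem to a computation with cycles.

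\section{General position}

\emph{We keep the following notation throughout the paper.}

\begin{subsec}\label{setup}
The field $k$ is algebraically closed, $A$ is a standard graded Gorenstein $k$-algebra, and $V=\Proj A$. We fix an integer $c$ with $3\le c\le\dim V$, assume that $A_\fp$ is regular for all primes of height at most $c$, and set $d=\dim V-c$.

Modules are finite and graded. Ideals, elements, and maps are homogeneous. Heights and codimensions are measured in $A$, unless another ring is named. A module is \emph{pure} of codimension $j$ if all its associated primes have height $j$. The zero module counts as pure and Cohen-Macaulay of every codimension. We write $\Omega_S^iM$ for an $i$th syzygy over a ring $S$, and $M\sim M'$ if $M$ and $M'$ become isomorphic after graded free modules are added.

An ideal is \emph{reduced} if it is a non-empty finite intersection of primes of height $c$. We let $\cI$ denote the set of primes of height $c$ when $d\ge1$, and th set of all reduced ideals when $d=0$.
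\end{subsec}

\begin{subsec}\label{bertini}
A \emph{general element} of a module $N$ is one from a suitable dense open subset of $N_m$, where $m$ is large. We use the following form of Bertini's theorem.

Let $V^\circ\subseteq V$ be smooth, irreducible, and locally closed. Let $\mathcal V$ be a vector bundle of rank $r$ on $V^\circ$. For $1\le i\le j\le r$, let $s_i$ be a general element of a module $N_i$ whose sheaf maps onto $\mathcal V$ over $V^\circ$. The scheme where $s_1,\dots,s_j$ are dependent in $\mathcal V$ is then empty or of pure codimension $r-j+1$ in $V^\circ$. It is irreducible if its dimension is positive. It is smooth off the locus where the rank drops by $2$, which has codimension at least $2(r-j+2)$.

This holds in every characteristic, as soon as the degree of $s_i$ exceeds those of the generators of $N_i$. Indeed, the $1$-jet of $s_i$ at a point, or its values at two distinct points, can then be prescribed. The usual counts on incidence varieties apply; irreducibility follows from that of the variety of triples $(\bs,p,p')$ with $p\ne p'$ and $\bs$ dependent at both points. The same argument works for general elements of a coset of $(N_i)_m$.
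\end{subsec}

\begin{subsec}\label{admissible}
A sequence $\ff=f_1,\dots,f_j$ of forms of positive degree, with $j\le c$, is \emph{admissible} if for every prime $\fp$ of height at most $c$ those $f_i$ that lie in $\fp$ are part of a regular system of parameters of $A_\fp$. Equivalently, the hypersurfaces $f_i=0$ cross normally outside a subset of $V$ of codimension greater than $c$. By semicontinuity of fiber dimension, this is an open condition on forms of fixed degrees.

When $\ff$ is admissible the ring $A/(\ff)$ is Gorenstein, and is regular at primes of height at most $c$. It is thus a normal domain if $j<c$, and reduced if $j=c$.

An ideal $\fq$ is \emph{planar} if it is radical, unmixed of height $c-1$, and satisfies $\edim(A/\fq)_\fp\le2$ for all primes $\fp\supseteq\fq$ of height $c$.
\end{subsec}

\begin{lemma}\label{choice}
\begin{enumerate}[\rm(1)]
\item Let $\fb$ be an ideal of height at least $c$, possibly the unit ideal, containing an admissible sequence $\ff$ of length $j<c$. If $\edim(A/\fb)_\fp<c-j$ for all primes $\fp\supseteq\fb$ of height $c$, then $\ff,h$ is admissible for general $h\in\fb$.
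\item If $\fq$ is planar and $\fb$ is reduced or is the unit ideal, then $c-2$ general elements of $\fq\cap\fb$ form an admissible sequence.
\end{enumerate}
Any degrees exceeding those of the generators of the ideal may be used.
\end{lemma}

\begin{proof}
Off the base locus, apply \ref{bertini} to the smooth loci of the partial intersections.

In (1), only finitely many primes $\fp$ of height $c$ contain $\fb$. For each one, $\fb$ spans a subspace of $\fp A_\fp/\fp^2A_\fp$ of dimension greater than $j$, so a general $h$ is independent of $\ff$ there.

In (2), the same argument applies at the finitely many primes of height $c$ at which $A/(\fq\cap\fb)$ is non-zero and is not a discrete valuation ring. On the remaining smooth part of $\Proj A/\fq$, general elements give $c-2$ sections of the conormal bundle, which has rank $c-1$. By \ref{bertini} they are independent outside codimension $2$.
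\end{proof}

\section{Biliaison and Bourbaki ideals}

This section adapts classical arguments, see \cite{PS,R2,K}, so as to keep all ideals in $\cI$.

\begin{subsec}
Reduced ideals $I$ and $I'$ differ by an \emph{elementary biliaison} if they contain a prime $\fz$ of height $c-1$ such that $A/\fz$ is normal and Cohen-Macaulay, and $I/\fz$ is isomorphic to a twist of $I'/\fz$. We say that $I$ and $I'$ are \emph{joined} if they are the ends of a finite sequence of elementary biliaisons whose other members lie in $\cI$. This restricts to an equivalence relation on $\cI$, whose classes we call \emph{biliaison classes}.
\end{subsec}

\begin{lemma}\label{twolinks}
If $I$ and $I'$ differ by an elementary biliaison, then some $J\in\cI$ is geometrically linked to both.
\end{lemma}

\begin{proof}
Set $Z=A/\fz$ and let $\omega$ be its canonical module. The module $\Hom_Z(\omega,IZ)$ is reflexive of rank one. By \ref{bertini}, a general element $\varphi$ of it has a non-zero reduced divisor, defined by an ideal $J\in\cI$ that shares no associated prime with $I$ or $I'$. The ideal $\varphi(\omega)$ is divisorial, so it equals $(I\cap J)Z$. Since it is a canonical module, $A/(I\cap J)$ is Gorenstein; see \cite[3.3.18]{BH}. Composing $\varphi$ with an isomorphism onto a twist of $I'Z$ gives the same conclusion for $I'\cap J$.
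\end{proof}

\begin{subsec}\label{bourbaki}
Let $S$ be a normal Gorenstein quotient of $A$ and $N$ a reflexive $S$-module of rank $r$. Assume that $N$ is \emph{orientable}, that is, $(\bigwedge^rN)^{**}$ is free. A sequence $\bs=s_1,\dots,s_{r-1}$ in $N$ defines a map
\[
\delta_{\bs}\colon N\to S(t)\,,\qquad v\mapsto s_1\wedge\dots\wedge s_{r-1}\wedge v\,.
\]
Let $I(\bs)$ be its image. If $\bs$ is independent in codimension $1$ on $S$, then $\bs$ is a basis of $\Ker\delta_{\bs}$. By the Depth Lemma, $I(\bs)$ is then the unit ideal or is unmixed of height $2$ in $S$. It is a proper ideal if $r\ge2$ and $\bs$ lies in $A_+N$. When it is proper and $N$ is maximal Cohen-Macaulay, $S/I(\bs)$ is Cohen-Macaulay.

A \emph{Bourbaki ideal} of $N$ is a proper ideal obtained in this way from the sum of $N$ and a free module. Equivalently, it is an ideal of height $2$ in $S$ that is, up to twist, a quotient of such a sum by a free submodule. We identify ideals of $S$ with their preimages in $A$.
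\end{subsec}

\begin{proposition}\label{class}
Let $\ff$ be admissible of length $c-2$, and let $N$ be an orientable reflexive module over $Y=A/(\ff)$. The Bourbaki ideals of $N$ that lie in $\cI$ form a non-empty subset of a single biliaison class, denoted $[N]$. Every reduced Bourbaki ideal of $N$ is joined to a member of $[N]$.

The class $[N]$ does not change when $N$ is twisted or free modules are added.
\end{proposition}

\begin{proof}
We may assume $r\ge2$. The ring $Y$ is regular and $N$ is locally free in codimension $2$ on $Y$, so \ref{bertini} gives $I(\bs)\in\cI$ for general $\bs$. After adding free modules, any two reduced Bourbaki ideals have the form $I(\bs)$ and $I(\bs')$ for the same $N$.

Call $\bs$ \emph{good} if $I(\bs)$ is reduced and $s_1,\dots,s_{r-2}$ are independent in codimension $2$ on $Y$. At a minimal prime of a reduced ideal $I(\bs)$, the sequence $\bs$ has corank exactly one. Order it so that $s_{r-1}$ has least degree, and add general multiples of $s_{r-1}$ to the other terms. This makes $\bs$ good and does not change $I(\bs)$.

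Let $\bs$ be good, let $v\in N$ be general, and set $\bs^+=v,s_1,\dots,s_{r-2}$. Apply \ref{bertini} to the quotient of $N$ by $s_1,\dots,s_{r-2}$ and, if $r\ge3$, to the quotient by $s_1,\dots,s_{r-3}$. These are bundles of ranks $2$ and $3$ outside codimension $3$ on $Y$. It follows that $\bs^+$ is good and that $I(\bs^+)$ is in $\cI$, provided it is proper. The element $a=\delta_{\bs}(v)$ is general in $I(\bs)$, so $Y/(a)$ is a normal domain by Lemma \ref{choice}(1). Both $I(\bs)/(a)$ and $I(\bs^+)/(a)$ are twists of $N/(\bs,v)$. As $\deg v$ is large, the second ideal is generated in positive degrees, so it is proper. Thus $I(\bs)$ and $I(\bs^+)$ differ by an elementary biliaison.

After $r-1$ such steps, $\bs$ has been replaced by a sequence of general elements. The same elements can be used for $\bs'$. The last assertion is clear from the definitions.
\end{proof}

\begin{lemma}\label{link}
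Let $\ff,a,b$ be admissible of length $c$, and suppose $(\ff,a,b)=I\cap J$ for reduced ideals $I$ and $J$ without common associated primes. For $Y=A/(\ff)$, the ideal $J$ is a Bourbaki ideal of $(\Omega_Y^2(A/I))^*$.
\end{lemma}

\begin{proof}
Choose an exact sequence $0\to E\to Y^2\oplus L\to IY\to0$, twists omitted, where $L$ is free and $Y^2$ maps onto $(a,b)$. Evaluation at the Koszul relation of $a$ and $b$ is a map $E^*\to Y$. It induces the inclusion $\Ext^2_Y(A/I,Y)\cong J/(\ff,a,b)\subseteq Y/(a,b)$, and yields an exact sequence $0\to L^*\to E^*\to JY\to0$.
\end{proof}

\section{Change of hypersurface}

Next we compare Bourbaki ideals on two different complete intersections.

\begin{theorem}\label{key}
Let $f_1,\dots,f_{c-3},F,F'$ be admissible, and set
\[
P=A/(f_1,\dots,f_{c-3})\,,\quad Y=P/(F)\,,\quad Y'=P/(F')\,,\quad U=P/(F,F')\,.
\]
Let $K$ be an orientable maximal Cohen-Macaulay $P$-module, $G$ a torsion-free $U$-module, and $K\to G$ a surjective map. The modules
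\[
E=\Ker(K/FK\to G)\quad\text{and}\quad E'=\Ker(K/F'K\to G)
\]
satisfy $[E^*]=[E'^*]$, where duals are taken over $Y$ and $Y'$, respectively.
\end{theorem}

\begin{proof}
We construct one normal Cohen-Macaulay quotient of $P$ on which Bourbaki ideals of $E^*$ and of $E'^*$ are isomorphic.

Set $H=\Hom_P(K,P)$. Let $N\subseteq H$ consist of the functionals that send $\Ker(K\to G)$ into $(F,F')$. The $U$-module $Q=H/N$ is torsion-free. As $K$ is maximal Cohen-Macaulay, $H/FH$ is the $Y$-dual of $K/FK$. Since $E$ contains $F'(K/FK)$, division by $F'$ identifies $N/FH$ with a twist of $E^*$. By symmetry, $N/F'H$ is a twist of $E'^*$. These modules are orientable, because they differ from $H/FH$ and $H/F'H$ only along a principal prime divisor.

Let $r$ be the rank of $H$, let $q$ be that of $Q$, and set $\ell=r-q$. Adding to the pair $N\subseteq H$ copies of $P\subseteq P$ and of $(F,F')\subseteq P$ adds only free summands to $N/FH$ and $N/F'H$. We may therefore assume $\ell\ge1$ and $q\ge2$. Choose general elements
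\[
t_1,\dots,t_{q-1}\in H\quad\text{and then}\quad s_1,\dots,s_\ell\in N\,,
\]
and form the sequences
\begin{align*}
\bs&=s_1,\dots,s_\ell,t_1,\dots,t_{q-1}&&\text{in }H\,,\\
\bs_F&=s_1,\dots,s_\ell,F't_1,\dots,F't_{q-1}&&\text{in }N/FH\,,\\
\bs_{F'}&=s_1,\dots,s_\ell,Ft_1,\dots,Ft_{q-1}&&\text{in }N/F'H\,.
\end{align*}
Set $Z=P/I(\bs)$.

Off $\Proj U$ the sheaves of $N$ and $H$ agree. There \ref{bertini} applies on the smooth loci of $P$, $Y$, and $Y'$. It shows that, off $\Proj U$, the ring $Z$ has codimension $c-1$ and is regular at primes of height at most $c$, while $Z/FZ$ and $Z/F'Z$ have codimension $c$, are generically reduced, and are irreducible if $d\ge1$.

Now let $\fp\supseteq(F,F')$ be a prime of $P$ whose height in $A$ is at most $c$. The modules $H_\fp$ and $Q_\fp$ are free over $P_\fp$ and $U_\fp$, respectively. Applying \ref{bertini} on the smooth locus of $\Proj U$, we get the following properties at every such $\fp$.
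\begin{enumerate}[\quad\rm(a)]
\item The $t_i$ are independent in $Q$.
\item The determinant of $s_1,\dots,s_\ell$ in $\Ker(H\otimes U\to Q)$ is a unit or a uniformizer of $U_\fp$.
\item The sequences $\bs_F$ and $\bs_{F'}$ are independent in $N/FH$ and $N/F'H$.
\end{enumerate}
For (a), one has $q-1$ sections of a bundle of rank $q$. For (c), after factoring out the $F't_i$, respectively the $Ft_i$, one has $\ell$ sections of a bundle of rank $\ell+1$. In each case dependence occurs only in codimension $2$ on $U$.

By (a) and (b), after renumbering the $s_i$ we can choose a basis
\[
e,\ s_2,\dots,s_\ell,\ t_1,\dots,t_{q-1},\ e'
\]
of $H_\fp$ for which $N_\fp=(e,s_2,\dots,s_\ell)+(F,F')H_\fp$. Modulo the other terms of $\bs$, write
\[
s_1=\alpha e+(\beta F'-\beta'F)e'\,.
\]
This gives $I(\bs)_\fp=(\alpha,\ \beta F'-\beta'F)$. If $\alpha$ is a unit, then $Z_\fp=0$. If not, then $\alpha,F,F'$ is a regular system of parameters of $P_\fp$ by (b), and (c) says that $\beta$ and $\beta'$ are units. In that case $Z_\fp$ is a discrete valuation ring, and \emph{both} $F$ and $F'$ are uniformizers.

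We conclude from \ref{bourbaki} that $Z$ is Cohen-Macaulay of codimension $c-1$. It is regular in codimension one, hence is a normal domain. On $Z$ we have
\[
\dv F=\Delta+X\quad\text{and}\quad\dv F'=\Delta+X'\,,
\]
where $\Delta$ is supported on $\Proj U$, while $X$ and $X'$ have no component there. The divisorial ideals of $X$ and $X'$ therefore satisfy $F'I_X=FI_{X'}$.

By (c) and \ref{bourbaki}, the ideal $I(\bs_F)$ is proper and unmixed, and no associated prime of it contains $F'$. It agrees with the ideal defining $Z/FZ$ after $F'$ is inverted. Hence it is the ideal of $X$, and it belongs to $\cI$. Likewise, $I(\bs_{F'})$ is the ideal of $X'$ and belongs to $\cI$. These two ideals differ by an elementary biliaison, so Proposition \ref{class} completes the proof.
\end{proof}

\begin{subsec}
A module $M$ is \emph{curvilinear} if it is pure of codimension $c$ and $\edim(A/\ann M)_\fp\le1$ for every associated prime $\fp$. By Lemma \ref{choice}(1), a pure module of codimension $c$ is curvilinear if and only if it is killed by an admissible sequence of length $c-1$.

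Let $\ff\subseteq\ann M$ be admissible of length $c-2$, and set $Y=A/(\ff)$. The module $\Omega_Y^2M$ is reflexive, and it is orientable because $M$ has codimension $2$ over $Y$. We set
\[
\cl M=[(\Omega_Y^2M)^*]\,.
\]
\end{subsec}

\begin{corollary}\label{independent}
For a curvilinear module $M$, the class $\cl M$ does not depend on $\ff$, and it does not change when $M$ is twisted. If $U$ is defined by an admissible sequence of length $c-1$ in $\ann M$, then $\cl M$ depends only on the stable class of $\Omega^1_UM$.
\end{corollary}

\begin{proof}
In the notation of Theorem \ref{key}, assume that $M$ is a $U$-module and set $G=\Omega_U^1M$. A surjection $U^r\to M$ gives an exact sequence $0\to Y^r\to\Omega^1_YM\to G\to0$, twists omitted. Thus $\Omega_Y^2M\sim\Omega_Y^1G$, and similarly over $Y'$. As $\Omega^1_YU$ is free, this proves the last assertion.

Theorem \ref{key}, applied with $K$ free, now shows that $Y$ and $Y'$ give the same class. By Lemma \ref{choice}(1), we can therefore replace the terms of $\ff$, one at a time, by general elements of $\ann M$. The same replacements serve for any two choices of $\ff$. Invariance under twists follows from Proposition \ref{class}.
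\end{proof}

\section{Exact sequences}\label{sec:exact}

Let $\cC$ denote the category of pure modules of codimension $c$ with radical annihilator. It is closed under submodules and direct sums, and its objects are curvilinear. For $M,M'\in\cC$ we write
\[
M\approx M'\quad\text{if}\quad\cl{M\oplus M''}=\cl{M'\oplus M''}\ \text{ for all }M''\in\cC\,.
\]
This equivalence relation is compatible with direct sums.

\begin{theorem}\label{rules}
\begin{enumerate}[\rm(1)]
\item If $0\to M_1\to M_2\to C\to0$ is exact in $\cC$ and $C$ is Cohen-Macaulay, then $M_2\approx M_1\oplus C$ and $C\approx C(1)$.
\item Let $D$ be Cohen-Macaulay of codimension $c-1$ and killed by a planar ideal. If $g$ is regular on $D$ and $D/gD$ is in $\cC$, then $D/gD\approx0$.
\end{enumerate}
\end{theorem}

Both parts come from the following consequence of Theorem \ref{key}.

\begin{proposition}\label{move}
Let $T$ be pure of codimension $c-1$ and killed by a planar ideal $\fq$. Let $D\subseteq T$ be Cohen-Macaulay of codimension $c-1$, and let $g$ be regular on $T$. If $T/D$ and $T/gD$ are curvilinear, then $\cl{T/D}=\cl{T/gD}$.
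\end{proposition}

\begin{proof}
Fix a large integer $m$. By Lemma \ref{choice}, there is an admissible sequence $f_1,\dots,f_{c-3},a,F$ with
\[
f_i\in\fq\,,\quad a\in\fq_{m+\deg g}\,,\quad F\in\ann(T/D)_m\,,
\]
and with $F$ regular on $T$. Admissibility is an open condition, so $f_1,\dots,f_{c-3},F,F'$ is admissible for $F'=a+\varepsilon Fg$ and general $\varepsilon\in k^\times$. We use the notation of Theorem \ref{key} for this sequence.

The form $F'$ acts on $T$ as $\varepsilon Fg$. Hence $M=D/FT$ is a $U$-module and, up to twists, there are exact sequences
\begin{equation}\label{two}
\begin{gathered}
0\to T/D\to D/FD\to M\to0\,,\\
0\to T/gD\to D/F'D\to M\to0\,.
\end{gathered}
\end{equation}
Lift $D\to M$ to a map of exact complexes
\[
(0\to K\to L_1\to L_0\to D\to0)\longrightarrow(0\to G\to H_1\to H_0\to M\to0)\,,
\]
with $L_i$ free over $P$ and $H_i$ free over $U$. By adding contractible free complexes to the source, we make this map surjective in every degree. Since $D$ is Cohen-Macaulay of codimension $2$ over $P$, the module $K$ is maximal Cohen-Macaulay and orientable. The module $G$ is torsion-free over $U$.

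The source stays exact modulo $F$, because $F$ is regular on $D$. The kernel of $L_i/FL_i\to H_i$ is free over $Y$, because $H_i$ has projective dimension at most one over $Y$. Taking kernels and using \eqref{two}, we see that $E=\Ker(K/FK\to G)$ is a second syzygy of a twist of $T/D$ over $Y$. In the same way, $E'$ is a second syzygy of a twist of $T/gD$ over $Y'$. Now apply Theorem \ref{key} and Corollary \ref{independent}.
\end{proof}

\begin{subsec}\label{lift}
Let $U$ be defined by an admissible sequence of length $c-1$, and let $M$ be a $U$-module that is pure of codimension $c$. There is an exact sequence
\[
0\to L\to T_0\to M\to0
\]
with $L$ free and $T_0$ torsion-free over $U$. Indeed, choose $0\ne h\in U$ killing $M$. As $U/(h)$ is Gorenstein and $M$ is pure, $M$ embeds in $L'/hL'$ for some free $U$-module $L'$. Let $T_0$ be its preimage in $L'$.

For every non-zero $g\in U$, the module $T_0/gL$ is an extension of $M$ by $L/gL$, so it is pure. Since $L$ and $gL$ are free, one has
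\[
\Omega^1_U(T_0/gL)\sim\Omega^1_UT_0\sim\Omega^1_UM\,.
\]
\end{subsec}

\begin{proof}[Proof of Theorem \emph{\ref{rules}}]
(1) Choose $U$ as in \ref{lift} so that $M_2$ is a $U$-module, and apply \ref{lift} to $M_1$. Choose a surjection $L_C\to C$ with $L_C$ free over $U$, and lift it to $M_2$. The module $T=T_0\oplus L_C$ maps onto $M_2$, and the kernel $D$ fits into an exact sequence
\[
0\to L\to D\to\Omega_U^1C\to0\,.
\]
This sequence splits, since $\Omega^1_UC$ is maximal Cohen-Macaulay and $U$ is Gorenstein. Thus $D\sim\Omega^1_UC$ and $\Omega^1_UT\sim\Omega^1_UM_1$.

For non-zero $g\in U$ of degree $j$, a free cover of $T$ gives an exact sequence
\[
0\to\Omega^1_UT\to\Omega^1_U(T/gD)\to D(-j)\to0\,.
\]
Its class is $g$ times the class obtained for $g=1$. The module $\Ext^1_U(D,\Omega^1_UT)$ is torsion, so for every large $j$ we can choose $g$ that splits the sequence. Then
\[
\Omega^1_U(T/gD)\sim\Omega_U^1(M_1\oplus C(-j))\,.
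\]
The $U$-module $T/gD$ is pure, being an extension of $M_2$ by $D/gD$, so it is curvilinear. Proposition \ref{move} and Corollary \ref{independent} give
\[
\cl{M_2}=\cl{T/gD}=\cl{M_1\oplus C(-j)}\quad\text{for all }j\gg0\,.
\]
Applied to split sequences, this shows that $\cl{M''\oplus C(i)}$ is independent of $i$ for every $M''\in\cC$. Applied to $0\to M_1\oplus M''\to M_2\oplus M''\to C\to0$, it then yields $M_2\approx M_1\oplus C$.

(2) Let $\fq$ be a planar ideal killing $D$, and take $M\in\cC$. By Lemma \ref{choice}, choose an admissible sequence $\ff,h$ of forms of degrees greater than $\deg g$, where $\ff\subseteq\fq\cap\ann M$ has length $c-2$ and $h$ kills $M\oplus D/gD$. Then $g$ is non-zero in the domain $U=A/(\ff,h)$. The ideal $\fq\cap(\ff,h)$ is planar, because it contains $\ff$.

Apply \ref{lift} to $M$, and Proposition \ref{move} to the inclusion $L\oplus D\subseteq T_0\oplus D$. This gives the first equality below:
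\[
\cl M=\cl{T_0/gL\oplus D/gD}=\cl{M\oplus D/gD}\,.
\]
The second one comes from \ref{lift} and Corollary \ref{independent}, since all the summands are $U$-modules.
\end{proof}

\section{Biliaison classes}

We attach two invariants to a module $M$ of codimension at least $c$.

\begin{subsec}\label{invariants}
The first one is the object
\[
W(M)=\tau_{>c}\RHom_A(M,A)
\]
of the graded derived category $\mathsf D(A)$. It is determined by the stable class of $\Omega^c_AM$, being a shift of $\tau_{>0}\RHom_A(\Omega_A^cM,A)$.

Call a prime $\fq$ of height $c-1$ an \emph{$R_1$-prime} if $A/\fq$ is regular in codimension one. Let $G^c(A)$ be the Grothendieck group of modules of codimension at least $c$, modulo the relations
\[
[M]=[M(1)]\quad\text{and}\quad[A/(\fq,g)]=0\ \text{ for all $R_1$-primes $\fq$ and all $g\notin\fq$}\,.
\]
The second invariant is the class $\gamma(M)$ of $M$ in $G^c(A)$.
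\end{subsec}

\begin{theorem}\label{classification}
Reduced ideals $I$ and $I'$ are joined if and only if $W(A/I)$ is isomorphic to a twist of $W(A/I')$ and $\gamma(A/I)=\gamma(A/I')$.
\end{theorem}

The proof uses two lemmas, one for each invariant. The second is based on the hulls of Auslander and Buchweitz \cite{AB}.

\begin{lemma}\label{cm}
If $C,C'\in\cC$ are Cohen-Macaulay and $\gamma(C)=\gamma(C')$, then $C\approx C'$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the category of modules $M$ of codimension at least $c$ with $\fp M_\fp=0$ for all primes $\fp$ of height $c$. By Lemma \ref{choice}(1), any finite set of objects of $\mathcal A$ consists of modules over a ring $B$ defined by an admissible sequence of length $c$. Maximal Cohen-Macaulay $B$-modules are in $\cC$, and Theorem \ref{rules}(2) gives $B\approx0$.

Let $\Gamma$ be the monoid of $\approx$-classes of Cohen-Macaulay modules in $\cC$. Each such module is a quotient of a free $B$-module, for some $B$, with Cohen-Macaulay kernel. Theorem \ref{rules}(1) therefore shows that $\Gamma$ is a group.

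Each $M\in\mathcal A$ has a finite resolution by maximal Cohen-Macaulay $B$-modules, for some $B$. Let $\chi(M)\in\Gamma$ be the alternating sum of its terms. By Theorem \ref{rules}(1) and Grothendieck's resolution theorem, $\chi$ is well defined, additive, and invariant under twists. By d\'evissage, it extends to the Grothendieck group of all modules of codimension at least $c$. It remains to prove $\chi(S/gS)=0$ when $S=A/\fq$ for an $R_1$-prime $\fq$, and $0\ne g\in S$.

Assume first that $g$ has large degree and reduced divisor. Choose an admissible sequence $\ff\subseteq\fq$ of length $c-2$, by Lemma \ref{choice}(2). The ideal $\fq$ is principal on $A/(\ff)$ at primes of height at most $c$. So for general $u\in\fq$ the ring $S'=A/(\ff,u)$ is reduced, is defined by a planar ideal, and coincides with $S$ at the minimal primes of $gS$. Here the degree of $u$ need not be related to that of $g$. By \ref{bertini}, a general lift of $g$ to $A$, still called $g$, is regular on $S'$, and $S'/gS'$ is reduced. Take a finite resolution of $S$ by maximal Cohen-Macaulay $S'$-modules $D_i$. It stays exact modulo $g$, and $D_i/gD_i\approx0$ by Theorem \ref{rules}(2). Thus $\chi(S/gS)=0$.

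In general, write $\dv g=\fp_1+\dots+\fp_m$, with repetitions allowed. General elements $g_i\in\fp_i$ have reduced divisors $\fp_i+\Delta_i$, with $\sum\Delta_i$ reduced. The fraction $g_1\cdots g_m/g$ lies in the normalization of $S$. The conductor has height at least $2$ in $S$, so a general element $h$ of it has reduced divisor, and $g_0=hg_1\cdots g_m/g$ is an element of $S$ with reduced divisor. The function $g\mapsto\chi(S/gS)$ turns products into sums, and it vanishes on $h,g_0,\dots,g_m$. Hence it vanishes on $g$.
\end{proof}

\begin{lemma}\label{hull}
If $M,M'\in\cC$ satisfy $W(M)\cong W(M')$, then there are Cohen-Macaulay modules $C,C'\in\cC$ with
\[
M\oplus C\approx M'\oplus C'\quad\text{and}\quad\gamma(M\oplus C)=\gamma(M'\oplus C')\,.
\]
\end{lemma}

\begin{proof}
Set $\fb=\ann(M\oplus M')$. When computed from an injective resolution of $A$, both $W(M)$ and $W(M')$ are complexes of $A/\fb$-modules. Their cohomology is bounded, and is killed by an ideal $\fs$ of height greater than $c$.

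We recall a standard fact. A complex with bounded, finite, $\fs$-torsion cohomology has a bounded below injective resolution by $\fs$-power-torsion modules. Every finitely generated subcomplex of this resolution lies in a finitely generated quasi-isomorphic one: add cycles that generate the cohomology, then kill superfluous classes by descending induction on the degree.

Used over $A/\fb$, this fact replaces $W(M)$ and $W(M')$ by finitely generated complexes $W_1$ and $W_1'$ killed by a power of $\fs$. Used over $A$, it represents the given isomorphism by quasi-isomorphisms $W_1\to W_2\gets W_1'$ of complexes killed by some $\fs^m$. By Lemma \ref{choice}(1), $\fb\cap\fs^m$ contains an admissible sequence of length $c$; let $B$ be the quotient that it defines. Then $W(M)\cong W(M')$ holds in $\mathsf D(B)$. By change of rings, there is a complex $W$ with
\[
\tau_{>0}\RHom_B(M,B)\cong W\cong\tau_{>0}\RHom_B(M',B)\,.
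\]

Choose bounded above resolutions $L\to W$ and $H\to\Hom_B(M,B)$ by finite free $B$-modules, with $H^i=0$ for $i>0$. The complex $\RHom_B(M,B)$ is represented by the cone $G$ of a map $L[-1]\to H$, and $G^i=H^i\oplus L^i$. Since $B$ is Gorenstein, $G^*=\Hom_B(G,B)$ has cohomology only in degree $0$, where it equals $M$. The cokernel of $(G^1)^*\to(G^0)^*$ is $N\oplus(H^0)^*$, where $N$ is the cokernel of $(L^1)^*\to(L^0)^*$. We obtain exact sequences
\[
0\to M\to N\oplus(H^0)^*\to C\to0\quad\text{and}\quad0\to C\to(G^{-1})^*\to(G^{-2})^*\to\cdots
\]
The second shows that $C$ is maximal Cohen-Macaulay over $B$. The first then shows that $N$ is pure, hence in $\cC$. From Theorem \ref{rules}, with $B\approx0$ and $\gamma(B)=0$, we get $M\oplus C\approx N$ and $\gamma(M\oplus C)=\gamma(N)$. The module $N$ depends only on $L$, so the same holds for $M'$ and a suitable $C'$.
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{classification}}]
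Suppose that $I$ and $I'$ differ by an elementary biliaison on $Z=A/\fz$. As $Z$ is Cohen-Macaulay of codimension $c-1$, the sequence $0\to IZ\to Z\to A/I\to0$ gives
\[
W(A/I)\cong\tau_{>c}\big(\RHom_A(IZ,A)[-1]\big)\,,
\]
so $W$ is preserved up to twist. One has $gIZ=g'I'Z$ for some non-zero $g,g'\in Z$. The module $Z/gIZ$ is an extension of $Z/gZ$ by a twist of $A/I$, so $\gamma$ is preserved as well.

Conversely, assume that the invariants agree. Apply Lemma \ref{hull} to $A/I$ and a suitable twist of $A/I'$. The resulting modules satisfy $\gamma(C)=\gamma(C')$, so $C\approx C'$ by Lemma \ref{cm}. As $C$ is invertible in the group $\Gamma$ from the proof of that lemma, it can be cancelled. We get
\begin{equation}\label{equal}
\cl{A/I}=\cl{A/I'}\,.
\end{equation}

By Lemma \ref{choice}(1) and \ref{bertini}, $c$ general elements of $I$ form an admissible sequence that links $I$ geometrically to some $J\in\cI$. Choose $J'$ in the same way for $I'$. Lemma \ref{link} gives $J\in\cl{A/I}$ and $J'\in\cl{A/I'}$, so $J$ and $J'$ are joined. By the first part of the proof their invariants agree, and hence \eqref{equal} holds also for $J$ and $J'$. Finally, Lemma \ref{link} and Proposition \ref{class} show that $I$ and $I'$ are both joined to members of the class $\cl{A/J}=\cl{A/J'}$.
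\end{proof}

The invariant $\gamma$ cannot be omitted.

\begin{example}
Let $V\subset\PP^4_{\mathbb C}$ be a smooth hypersurface of degree at least $5$, let $S\subset V$ be a smooth hyperplane section, and take $c=3$. Passing to cycles maps $G^3(A)$ onto the cokernel of $\CH_0(S)\to\CH_0(V)$. This cokernel is non-zero because $V$ has a non-zero holomorphic $3$-form; see \cite{BS}. So there are points $p\in V$ and $q\in S$ with different invariants $\gamma$, and these points are not joined. On the other hand, each one is geometrically linked to any third point, since two distinct points form an arithmetically Gorenstein scheme.
\end{example}

\section{Projective space}

In this section $A=k[x_0,\dots,x_n]$ and $3\le c\le n$. We write $I_X$ for the saturated ideal of a subscheme $X\subset\PP^n$.

\begin{theorem}\label{main}
For non-empty reduced subschemes $X,X'\subset\PP^n$ of pure codimension $c$, the following conditions are equivalent.
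\begin{enumerate}[\quad\rm(i)]
\item There is a sequence $X=X_0,X_1,\dots,X_{2m}=X'$ of reduced subschemes in which consecutive members are geometrically linked, and $X_1,\dots,X_{2m-1}$ are irreducible if $c<n$.
\item The schemes $X$ and $X'$ are connected by an even number of algebraic Gorenstein links.
\item The module $\Omega_A^c(A/I_X)$ is stably isomorphic to a twist of $\Omega^c_A(A/I_{X'})$.
\item The complex $W(A/I_X)$ is isomorphic to a twist of $W(A/I_{X'})$.
\end{enumerate}
In {\rm(i)}, each $X_i\cup X_{i+1}$ can be chosen to be a twisted anticanonical divisor on a normal arithmetically Cohen-Macaulay variety.
\end{theorem}

What remains to be shown is that the second invariant vanishes. The argument combines Quillen's trick \cite[\S7]{Q} with a smoothing of cycles in the spirit of Hironaka \cite{Hi}.

\begin{proposition}\label{vanishing}
One has $G^c(A)=0$.
\end{proposition}

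\begin{proof}
It suffices to prove $\gamma(S)=0$ when $S=A/\fp$ for a prime $\fp$ of height at least $c$. After a general change of coordinates, $S$ is finite over $k[x_0,\dots,x_{n-1}]$. Make $S[t]$ a finite $A$-algebra by letting $x_n$ act as $t$. If $x$ denotes the image of $x_n$ in $S$, then there is an exact sequence
\[
0\to S[t](-1)\xrightarrow{\ t-x\ }S[t]\to S\to0\,.
\]
When $\fp$ has height greater than $c$, the module $S[t]$ has codimension at least $c$, so $\gamma(S)=0$. It follows that $\gamma(M)$ depends only on the $d$-dimensional cycle of $M$, and we regard $\gamma$ as a function on cycles. On a $(d+1)$-dimensional subvariety that is regular in codimension one, it vanishes on the divisor of every ratio of forms.

Now let $X=\Proj S$ have dimension $d$, and assume first that $X$ is regular in codimension one. As $d\le n-3$, a general projection to $\PP^{n-1}$ maps $X$ isomorphically onto its image, outside a subset of dimension at most $d-2$. Indeed, the double points have dimension at most $2d+1-n$, and the ramification locus on the smooth part has smaller dimension. The cone over the image is thus regular in codimension one, and its coordinate ring agrees with $S[t]$ in codimension one. The divisor of $t-x$ on the cone is $X$, so $\gamma(X)=0$. This covers the case $d=0$.

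Finally, let $X$ be any variety of dimension $d\ge1$, with normalization $\widetilde X$. Choose $m$ so that $\cO(m+1)$ and $\cO(2m+1)$ are very ample on $\widetilde X$. The scroll
\[
R=\PP\big(\cO(m+1)\oplus\cO(2m+1)\big)
\]
over $\widetilde X$ is normal of dimension $d+1$, and its tautological line bundle $\Lambda$ is very ample. Let $\Sigma\cong\widetilde X$ be the section given by the quotient $\cO(m+1)$, and let $v$ be its equation. The bundle $\mathcal L=\Lambda(\Sigma)$ restricts to $\cO(1)$ on $\Sigma$, and its direct image is $\cO(1)\oplus\cO(m+1)\oplus\cO(2m+1)$. So the coordinates $x_i$ extend to sections of $\mathcal L$.

Let $X_1$ be the divisor of a general section $\lambda$ of $\Lambda$. It is integral and regular in codimension one. Moreover, $X_1\cap\Sigma$ is reduced, and $\Sigma\to X$ is an isomorphism near its generic points. For general sections $\lambda_0,\dots,\lambda_n$ of $\Lambda$, set
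\[
\varphi=(x_0+v\lambda_0:\dots:x_n+v\lambda_n)\colon R\to\PP^n\,.
\]
There are no base points on $\Sigma$, where $\varphi$ is the normalization map of $X$. There are none elsewhere, because $n+1>\dim R$.

Let $R'$ be either $R$ or $X_1$, and set $e=\dim R'\le n-2$. We claim that $\varphi|_{R'}$ is an isomorphism onto its image outside a subset of dimension at most $e-2$. At a point $p\notin\Sigma$, the $1$-jets of the sections $x_i+v\lambda_i$ can be prescribed, and so can their values, independently of the values at any other point. Hence the pairs $p\ne p'$ in $R'$ with $p\notin\Sigma$ and $\varphi(p)=\varphi(p')$ form a set of dimension at most $2e-n\le e-2$. The ramification locus on the smooth part of $R'\smallsetminus\Sigma$ has dimension at most $2e-1-n$. At a general point of each component of $R'\cap\Sigma$, the map $\varphi|_{R'\cap\Sigma}$ is an embedding and the normal derivative of $\varphi$ can be prescribed, so $\varphi|_{R'}$ is unramified there. The claim follows.

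Thus $\varphi(R)$ and $\varphi(X_1)$ are birational to $R$ and $X_1$, and are regular in codimension one. The divisor on $\varphi(R)$ of the rational function $v\lambda/(x_0+v\lambda_0)$ is $X+\varphi(X_1)$ minus a hyperplane section. We get $\gamma(X)=-\gamma(\varphi(X_1))$, which is zero by the preceding case.
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{main}}]
Clearly (i) implies (ii). That (ii) implies (iii) is the known part of Rao's correspondence; see \cite{N1} or \cite{MN1}. By \ref{invariants}, (iii) implies (iv). If (iv) holds, then $I_X$ and $I_{X'}$ are joined, by Theorem \ref{classification} and Proposition \ref{vanishing}. Lemma \ref{twolinks} replaces each elementary biliaison by two geometric links of the stated form.
\end{proof}

\begin{corollary}\label{generic}
Let $X$ and $X'$ be unmixed subschemes of codimension $c$ that are complete intersections at their generic points. If they are connected by algebraic Gorenstein links, then they are connected by a chain of geometric links of the same parity, whose intermediate members are reduced, and are irreducible if $c<n$.
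\end{corollary}

\begin{proof}
Any $c$ general elements of $I_X$ generate it at its minimal primes. By \ref{bertini}, they link it geometrically to an ideal in $\cI$. Do the same for $X'$, and link one of the two results once more if the given chain has odd length. Then apply Theorem \ref{main}.
\end{proof}

\begin{corollary}
\begin{enumerate}[\rm(1)]
\item Any two non-empty finite sets of points in $\PP^n$ are the ends of a sequence of finite sets of distinct points, in which consecutive members are disjoint and have arithmetically Gorenstein union.
\item Every arithmetically Cohen-Macaulay subvariety of dimension at least $1$ and codimension at least $3$ is connected to a linear space by geometric links between arithmetically Cohen-Macaulay varieties.
\item Two integral curves in $\PP^n$, with $n\ge4$, are connected by an even number of geometric links between integral curves if and only if their Rao modules are isomorphic up to twist.
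\end{enumerate}
\end{corollary}

\begin{proof}
In (1) and (2) the complexes $W$ vanish, and links preserve the Cohen-Macaulay property. For a curve $X$, the only cohomology module of $W(A/I_X)$ is $\Ext^n_A(A/I_X,A)$. By local duality it is a twist of the $k$-dual of the Rao module $\bigoplus_j\operatorname{H}^1(\PP^n,\cI_X(j))$.
\end{proof}

\end{document}
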